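\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Phibar}{\overline{\Phi}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\flow}{flow}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Lower Bounds for Terminal Cut and Flow Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

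\begin{abstract}
We study how far a graph can be compressed when only the cuts or the flows among $k$ designated terminals must be approximately preserved. We prove superpolynomial lower bounds for both problems. They hold for arbitrary data structures, even in the for-each model, and for the number of vertices of a sparsifier.

The first problem is to approximate minimum cuts between sets of terminals. For undirected graphs and $k^{-1/3}\le\eps\le 10^{-6}$, a $(1\pm\eps)$ sketch needs size $k^{\Omega(1/\eps^2)}$, and the bound reaches $2^{\Omega(k)}$ at $\eps=\Theta(1/\sqrt k)$. Thus cut sparsifiers of size $\poly(k/\eps)$, or even $f(\eps)\poly(k)$, do not exist. For $\beta$-balanced directed graphs and large $k$, the exponent gains a factor of $\log\beta$. For general directed graphs, every constant approximation factor requires size $k^{\Omega(\log k)}$.

The second problem is to approximate multicommodity flows between terminals in an undirected graph. We show that approximation factor $q$ requires size $2^{k^{\Omega(1/q^3)}}$, for all $q$ up to a constant times $(\log k/\log\log k)^{1/3}$. In particular, flow sparsifiers of constant quality need $2^{k^{\Omega(1)}}$ vertices. This answers in the negative the question of whether polynomially many Steiner vertices suffice for constant quality.
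\end{abstract}

\section{Introduction}

A cut sparsifier replaces a graph by a small object from which cut values can be read off approximately. For an undirected graph on $n$ vertices, a reweighted subgraph with $O(n\log n/\eps^2)$ edges preserves every cut up to a factor of $1\pm\eps$~\cite{BK96}, and $O(n/\eps^2)$ edges are enough~\cite{BSS12}. If each cut only has to be preserved with constant probability, which is called the \emph{for-each} model, then $\widetilde O(n/\eps)$ bits suffice~\cite{ACK16}.

Directed graphs can be compressed in the same way when they are \emph{$\beta$-balanced}, that is, when the two directions of every cut differ in weight by a factor of at most $\beta$~\cite{EMPS16,IT18,CCPS21}. Cheng, Li, Lin, Tai, Woodruff, and Zhang~\cite{CLL24} proved that the known upper bounds are optimal. Up to logarithmic factors, the sketch size is $n\sqrt\beta/\eps$ in the for-each model, and $n\beta/\eps^2$ when all cuts must be preserved at once.

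All of these bounds grow with $n$. In distributed and divide-and-conquer algorithms, however, a piece of a graph often meets the rest only in a set $T$ of $k\ll n$ \emph{terminals}. The rest of the graph then needs to know just one number for each $S\subset T$: the minimum weight of a cut in the piece that separates $S$ from $T\setminus S$. For routing problems, it needs to know which multicommodity demands between the terminals the piece can carry. A graph that preserves this information up to a factor of $q$ is called a \emph{cut sparsifier} or a \emph{flow sparsifier} of \emph{quality} $q$, respectively. Its non-terminal vertices are called \emph{Steiner vertices}. The basic question is whether $n$ can be replaced by a polynomial in $k$:
\begin{quote}
\emph{Can terminal cuts and flows be preserved up to $1\pm\eps$ in size $\poly(k/\eps)$? Can they at least be preserved up to a constant factor in size $\poly(k)$?}
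\end{quote}

Both extremes of the tradeoff between size and quality have been studied for undirected graphs. Without Steiner vertices, quality $O(\log k/\log\log k)$ is achievable for cuts and for flows~\cite{Moi09,LM10}, and quality about $\sqrt{\log k}$ is necessary~\cite{MM10}. Quality $1$ is achievable for cuts with $2^{2^k}$ vertices~\cite{HKNR98} and requires size $2^{\Omega(k)}$~\cite{KR13,KR14}. For flows, it is not achievable in any size that depends only on $k$~\cite{KM23}.

In between, positive results need extra assumptions. Chuzhoy~\cite{Chu12} constructed cut and flow sparsifiers of constant quality whose size depends on the total capacity at the terminals; see also~\cite{KW12}. Andoni, Gupta, and Krauthgamer~\cite{AGK14} obtained quality $1+\eps$ in size $\poly(k/\eps)$ for quasi-bipartite graphs and asked what is possible in general. Chen and Tan~\cite{CT25} obtained such cut sparsifiers for planar graphs.

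The closest earlier lower bounds concern sparsifiers that are built by contracting vertices of the input graph~\cite{CT24,CT25,CTY26}. They do not constrain other graphs or data structures. Indeed, contraction is provably wasteful on quasi-bipartite graphs~\cite{CT25}. To our knowledge, neither question above had been answered for unrestricted sparsifiers.

\subsection{Our Results}

We answer the first question in the negative for both cuts and flows. We answer the second in the negative for undirected flows and for directed cuts. Each theorem below asserts that the stated size is needed on some graph with $k$ terminals. The definitions are in Section~\ref{sec:prelim}.

\medskip
{\noindent\bf Terminal Cut Sketch for Balanced Graphs.}
When the size is measured in $k$ rather than $n$, the parameters $\eps$ and $\beta$ move into the exponent.

\begin{restatable}[Terminal Cuts in Balanced Graphs]{theorem}{ThmBalanced}
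\label{thm:balanced}
Let $\beta\ge1$ and $0<\eps\le10^{-6}$, and let $k\ge 2\beta^2/\eps^2$. On $\beta$-balanced graphs with $k$ terminals, a $(1\pm\eps)$ for-each terminal cut sketch needs
\[
2^{\Omega\left(\log(2\beta)\cdot\log(\eps^2k/\beta^2)\,/\,\eps^2\right)}
\]
bits. The same bound holds for the number of vertices of a cut sparsifier of quality $1+\eps$. For $\beta=1$, the hard graphs are undirected.
\end{restatable}

For undirected graphs and $\eps\ge k^{-1/3}$, the bound is $k^{\Omega(1/\eps^2)}$. This excludes size $f(\eps)\poly(k)$ for every function $f$. At $\eps=\sqrt{2/k}$ the bound is $2^{\Omega(k)}$, so from this accuracy on, listing all $2^k$ cut values is optimal up to the constant in the exponent.

\medskip
{\noindent\bf Terminal Cut Sketch for General Directed Graphs.}
Without balance, no constant approximation factor is achievable in polynomial size.

\begin{restatable}[Terminal Cuts in Directed Graphs]{theorem}{ThmDirected}
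\label{thm:directed}
Let $k$ be sufficiently large and let $1\le q\le\sqrt{\log k}$. On directed graphs with $k$ terminals, a for-each terminal cut sketch with factor $q$ needs
\[
2^{\Omega\left(\log^2k\,/\,(q^2\log^2(2q))\right)}
\]
bits. The same bound holds for the number of vertices of a cut sparsifier of quality $q$.
\end{restatable}

\medskip
{\noindent\bf Flow Sketch for Undirected Graphs.}
Our strongest bound is for multicommodity flows.

\begin{restatable}[Flows in Undirected Graphs]{theorem}{ThmFlow}
\label{thm:flow}
There is a constant $c>0$ such that the following holds for all sufficiently large $k$ and all $1\le q\le c\,(\log k/\log\log k)^{1/3}$. On undirected graphs with $k$ terminals, a for-each flow sketch with factor $q$ needs
\[
2^{k^{\Omega(1/q^3)}}
\]
bits. The same bound holds for the number of vertices of a flow sparsifier of quality $q$.
\end{restatable}

Consequently, flow sparsifiers of polynomial or quasi-polynomial size have worst-case quality $\Omega((\log k/\log\log k)^{1/3})$. This is the cube root of what is achievable with no Steiner vertices at all.

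One case of the second question remains open. For undirected cuts and fixed $\eps$, Theorem~\ref{thm:balanced} gives only a polynomial bound, whose degree grows as $1/\eps^2$. We do not know whether undirected cut sparsifiers of constant quality and polynomial size exist.

\subsection{Our Techniques}

As in~\cite{ACK16,CCPS21,CLL24}, we encode a long bit string $\sigma$ in a graph so that a sketch reveals any chosen bit. Each bit $\sigma_j$ owns a set of edges, which are heavy if $\sigma_j=1$ and light if $\sigma_j=0$. These edges must be the bottleneck for query $j$. The difficulty is that there are far more bits than terminals, so the flow for query $j$ has to cross the edges of many other bits, and it must get through even when they are light.

We obtain this from an arrangement of hyperplanes in Gaussian space $\R^d$. The Steiner vertices are the cells of the arrangement, the edges are its facets, and each bit owns some hyperplanes. A flow that moves in direction $v$ loads a hyperplane with normal $h$ in proportion to $|\inner{v,h}|$. There are $2^{\Omega(d)}$ nearly orthogonal directions, so that many flows can each saturate their own hyperplanes while passing freely through all the others. The remaining task is to steer flow in a space of dimension $d\gg\log k$ using only $k$ terminals.

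\medskip
{\noindent\bf Terminal Cut Lower Bounds.}
We place the terminals at random points of $\R^d$ and attach each one to the points that are $\rho$-correlated with it. When $\rho^2d$ is a small multiple of $\log k$, the $k$ terminals behave like a continuum. To query a direction $\theta$, we make the terminals on one side of $\theta^\perp$ sources and the others sinks. Most of the supply cancels inside the cells, but a $\Theta(\rho)$ fraction has to travel in direction $\theta$. Taking $\rho=\Theta(\eps)$ gives $d=\Theta(\log k/\eps^2)$.

In a $\beta$-balanced graph, a terminal can be switched off at a $1/\beta$ fraction of its usual cost. We can then use only the terminals that are furthest out in the directions $\pm\theta$. This strengthens the signal by a factor of $\sqrt{\log\beta}$, and so allows a dimension that is larger by a factor of $\log\beta$.

\medskip
{\noindent\bf Flow Lower Bound.}
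Different commodities do not cancel, so each can be given its own coordinate direction, and the dimension can be polynomial in $k$. The obstacle is now that a terminal is attached to cells all over the space. Flow can bypass any hyperplane by visiting a terminal.

To make this expensive, we put one copy of the cell graph at every vertex of a graph of large girth, and we join the copies by edges that preserve the cell. The girth forces each commodity to follow a prescribed long path. At every step of that path it has to flip the sign of its coordinate. The terminals have enough capacity for only $O(1)$ visits per unit of demand, so nearly all of the flips must go through the hyperplanes.

\medskip
Several ingredients have precedents. High-dimensional geometry was used for sparsifiers without Steiner vertices in~\cite{MM10}. Prescribing an anisotropic cut cost by weakening a family of planes is an idea from homogenization~\cite{BK18}. Fibers over a base graph of large girth appear in integrality gaps for $0$-extension~\cite{ST21}. Hadamard matrices are used to spread information over many edges in~\cite{CLL24}, and we use them to spread a bottleneck over many commodities.

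\section{Preliminaries}
\label{sec:prelim}

Let $G=(V,E,w)$ be a finite directed graph with nonnegative weights, which we also call capacities. For $U\subseteq V$, let $w(U,V\setminus U)$ be the total weight of the edges leaving $U$. For cut problems, we view an undirected edge as two opposite edges of equal weight. A strongly connected graph is \emph{$\beta$-balanced} if $w(U,V\setminus U)\le\beta\cdot w(V\setminus U,U)$ for all $U$.

We write $\gamma$ for the standard Gaussian measure on $\R^d$, and $\gamma(a)$ for its density. Norms of functions are taken with respect to Gaussian measure. In one dimension, $\varphi$ is the density, $\Phibar(x)=\int_x^\infty\varphi$ is the tail, and $Z$ is a standard Gaussian variable. We write $x_+=\max\{x,0\}$ and $x_-=\max\{-x,0\}$.

\paragraph{Terminal Sketches and Sparsifiers.}
Fix a set $T\subseteq V$ of $k$ terminals. A \emph{cut query} is a set $S\subseteq T$, and its value is
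\[
\cut_G(S)=\min\{w(U,V\setminus U): U\cap T=S\}.
\]
A \emph{flow query} to an undirected graph is a list $D$ of commodities. Each commodity is a pair of distinct terminals with a positive demand. The value $\flow_G(D)$ is the largest $\lambda$ such that $\lambda$ times every demand can be routed simultaneously within the capacities. We write $\val_G(Q)$ for the value of a query $Q$ of either kind.

\begin{definition}[For-Each Sketch]
A for-each sketch with factor $q$ consists of a randomized encoder and decoder. The encoder maps $G$ to a bit string. For every fixed query $Q$, the decoder, given this string and $Q$, returns a number in $[\val_G(Q),\,q\cdot\val_G(Q)]$ with probability at least $2/3$. In a $(1\pm\eps)$ sketch, the interval is $[(1-\eps)\val_G(Q),\,(1+\eps)\val_G(Q)]$ instead.
\end{definition}

\begin{definition}[Sparsifier]
A cut (respectively, flow) sparsifier of quality $q$ for $G$ is any graph $G'$ containing the terminals such that $\val_G(Q)\le\val_{G'}(Q)\le q\cdot\val_G(Q)$ for all cut (respectively, flow) queries $Q$.
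\end{definition}

A construction may use fewer than $k$ terminals. Each missing terminal can be attached to an existing one by an undirected edge, placed on the same side of every cut query, and given no demand.

\paragraph{Separated Families.}
All three lower bounds come from the following object.

\begin{definition}[Separated Family]
A \emph{$q$-separated family of length $N$} consists of graphs $G_\sigma$ for $\sigma\in\{0,1\}^N$ on a common terminal set, queries $Q_1,\dots,Q_N$, and thresholds $\tau_1,\dots,\tau_N>0$ such that
\[
\val_{G_\sigma}(Q_j)\ge\tau_j\ \text{ if }\sigma_j=1,
\qquad
\val_{G_\sigma}(Q_j)\le\tau_j/q\ \text{ if }\sigma_j=0.
\]
The family is \emph{$W$-bounded} if all thresholds lie in $[1/W,W]$ and, for flow queries, so do all individual demands and the total demand of each query.
\end{definition}

We use the standard lower bound for the Index problem.

\begin{lemma}[\cite{KNR99}]
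\label{lem:index}
Alice holds $\sigma\in\{0,1\}^N$ and Bob holds $j\in[N]$. Any randomized one-way protocol in which Bob outputs $\sigma_j$ with probability at least $2/3$ on every input uses $\Omega(N)$ bits.
\end{lemma}

\begin{lemma}
\label{lem:reduction}
Suppose there is a $W$-bounded $q$-separated family of length $N$.
\begin{enumerate}
\item Every for-each sketch with factor less than $q$ uses $\Omega(N)$ bits on some $G_\sigma$.
\item Let $0<\eta\le1$. If every $G_\sigma$ has a sparsifier of quality $q/(1+\eta)$ with at most $M$ vertices, then $N=O(M^2\log(MW/\eta))$. In particular, $M=\Omega(N^{1/3})$ whenever $\log(W/\eta)\le N^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Alice sends a sketch of $G_\sigma$, and Bob outputs $1$ exactly when the estimate for $Q_j$ is at least $\tau_j$. Lemma~\ref{lem:index} applies.

For (2), take a sparsifier of $G_\sigma$ and merge parallel edges. Cap every capacity at $W^2$, and then round it up to a multiple of $\Delta=\eta/(4M^2W^2)$. If $\sigma_j=1$, the value of $Q_j$ is still at least $\tau_j$. Indeed, a cut that contains a capped edge has weight at least $W^2\ge\tau_j$, and a routing of $\tau_j$ times the demands along simple paths puts at most $W^2$ units on an edge.

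Rounding adds at most $M^2\Delta$ capacity in total. This raises a cut value by at most $M^2\Delta$. It raises a flow value by at most $M^2\Delta W$, because deleting $M^2\Delta$ units of path flow restores feasibility and every demand is at least $1/W$. So if $\sigma_j=0$, the new value is at most $\tau_j/(1+\eta)+\eta\tau_j/4<\tau_j$. The rounded graph therefore determines $\sigma$, and there are at most $(W^2/\Delta+2)^{M^2}$ rounded graphs.
\end{proof}

\section{Gaussian Cell Graphs}
\label{sec:cells}

In this section, we define the gadget that all three constructions share, and prove the lemmas about it that we need.

Consider finitely many distinct affine hyperplanes in $\R^d$, where $d\ge2$. The \emph{cells} are the connected components of the complement of their union. We write $[a]$ for the cell containing $a$, which is defined for almost every $a$. Two cells that are separated by exactly one hyperplane share a \emph{facet} $F$ of dimension $d-1$. The \emph{cell graph} has the cells as vertices and the facets as edges. Let $h_F$ be a unit normal of $F$, and define
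\[
\area(F)=\sqrt{2\pi}\int_F\gamma(a)\,da,
\]
where $da$ is $(d-1)$-dimensional volume. For a unit vector $h$, the facets in the hyperplane $\{\inner{h,a}=x\}$ have total area $e^{-x^2/2}$.

\begin{lemma}[Reflection Flow]
\label{lem:reflection}
Let $v$ be a unit vector and write $a^*=a-2\inner{a,v}v$. Let $\omega$ be one of the two functions $\omega(u)=1$ and $\omega(u)=\sqrt{2\pi}\,u$. For each $a$ with $\inner{a,v}>0$, send $\omega(\inner{a,v})\,d\gamma(a)$ units of flow from $[a]$ to $[a^*]$ through the cells met by the segment from $a$ to $a^*$. Then the load on every facet $F$ is at most $|\inner{v,h_F}|\cdot\area(F)$.
\end{lemma}

\begin{proof}
Both choices of $\omega$ satisfy
\[
\int_x^\infty\omega(u)\varphi(u)\,du\le e^{-x^2/2}=\sqrt{2\pi}\,\varphi(x)\qquad\text{for all }x\ge0.
\]
Write $a=b+uv$ with $b\in v^\perp$. For almost every $b$, the line $b+\R v$ lies in no hyperplane and avoids the intersection of any two of them. So almost every segment traces a path in the cell graph. If $\inner{v,h_F}=0$, these paths do not use $F$.

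Otherwise, projection along $v$ maps $F$ bijectively onto a set $F'\subseteq v^\perp$ and multiplies volume by $|\inner{v,h_F}|$. Let $b+x(b)v$ be the point of $F$ above $b\in F'$. The segment of $a$ crosses $F$ exactly when $b\in F'$ and $u>|x(b)|$. Writing $\gamma'$ for the Gaussian density on $v^\perp$, the load is
\[
\int_{F'}\gamma'(b)\int_{|x(b)|}^\infty\omega(u)\varphi(u)\,du\,db
\le\sqrt{2\pi}\int_{F'}\gamma'(b)\varphi(x(b))\,db
=|\inner{v,h_F}|\cdot\area(F).\qedhere
\]
\end{proof}

We describe a cut of the cell graph by a labeling $y$ of the cells with $0$ and $1$, where $1$ is the source side. We also view $y$ as the function $a\mapsto y([a])$ on $\R^d$.

\begin{lemma}[Encoding a String]
\label{lem:encoding}
Let $0<\delta<1$ and $N=\lfloor e^{\delta^2d/4}\rfloor$. There are unit vectors $\theta_1,\dots,\theta_N\in\R^d$ with the following property. For $\sigma\in\{0,1\}^N$, take the cell graph of the hyperplanes $\theta_j^\perp$. Give each facet $F\subseteq\theta_j^\perp$ weight $\area(F)$ if $\sigma_j=1$, and weight $\delta\cdot\area(F)$ if $\sigma_j=0$. Let $P_\sigma(y)$ be the weight of the facets cut by $y$, and let $L_j(a)=\sqrt{2\pi}\inner{a,\theta_j}$.
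\begin{enumerate}
\item If $\sigma_j=1$, then $P_\sigma(y)\ge\int L_j\,y\,d\gamma$ for every labeling $y$.
\item If $\sigma_j=0$, then the labeling $y_j=\mathbf 1[\inner{a,\theta_j}>0]$ has $P_\sigma(y_j)=\delta$ and $\int L_j\,y_j\,d\gamma=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $\theta_j$ uniformly from $\{\pm1/\sqrt d\}^d$. By Hoeffding's inequality, a fixed pair has $|\inner{\theta_i,\theta_j}|>\delta$ with probability at most $2e^{-\delta^2d/2}$. There are fewer than $N^2/2$ pairs, so we can fix a choice with $|\inner{\theta_i,\theta_j}|\le\delta$ for all $i\ne j$.

For (1), apply Lemma~\ref{lem:reflection} with $v=\theta_j$ and $\omega(u)=\sqrt{2\pi}\,u$. The load on each facet is at most its weight. Moreover,
\[
\int L_j\,y\,d\gamma=\int_{\inner{a,\theta_j}>0}L_j(a)\bigl(y(a)-y(a^*)\bigr)\,d\gamma(a),
\]
which is at most the amount of flow whose endpoints have different labels. All such flow crosses a cut facet, so this amount is at most $P_\sigma(y)$.

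For (2), $y_j$ cuts exactly the facets in $\theta_j^\perp$, which have total area $1$, and $\sqrt{2\pi}\,\E[Z_+]=1$.
\end{proof}

To attach terminals, we use the Mehler kernel. For $0<\rho\le1/2$, let $K(\cdot,t)$ be the density of the distribution $\mathcal N(\rho t,(1-\rho^2)I)$ with respect to $\gamma$. For $g:\R\to\R$, let $T_\rho g(u)=\E\,g(\rho u+\sqrt{1-\rho^2}\,Z)$. We use the following standard facts (see~\cite[Chapter 11]{OD14}).
\begin{itemize}
\item $T_\rho$ multiplies the Hermite polynomial of degree $i$ by $\rho^i$.
\item $K$ is symmetric, and $\iint K^2\,d\gamma\,d\gamma=(1-\rho^2)^{-d}\le e^{2\rho^2d}$.
\item (Hypercontractivity) $\norm{T_\nu g}_2\le\norm{g}_{1+\nu^2}$ for all $0\le\nu\le1$.
\end{itemize}

\begin{lemma}[Sampling Terminals]
\label{lem:sampling}
Let $\theta$ be a unit vector and $g:\R\to[-1,1]$. Draw $t_1,\dots,t_m$ independently from $\gamma$, and let $\widehat g(a)=\frac1m\sum_{i}g(\inner{t_i,\theta})K(a,t_i)$. Then
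\[
\E\,\bigl\|\widehat g-(T_\rho g)(\inner{\cdot,\theta})\bigr\|_1\le e^{\rho^2d}/\sqrt m.
\]
\end{lemma}

\begin{proof}
By the symmetry of $K$, the mean of $\widehat g(a)$ is $(T_\rho g)(\inner{a,\theta})$. Its variance is at most $\frac1m\int K(a,t)^2\,d\gamma(t)$. Integrate over $a$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Terminal Cut Sketch for Balanced Graphs}

In this section, we prove the lower bound for $(1\pm\eps)$ sketches.

\ThmBalanced*

Let $p=1/(2\beta)$, and let $r\ge0$ satisfy $\Phibar(r)=p$. Set
\[
\ell=\ln(2\beta),\qquad \mu=\varphi(r)/p,\qquad \lambda=400\eps,\qquad \rho=\lambda/(2\mu).
\]
Let $g(u)$ be $1$ for $u>r$, be $-1$ for $u<-r$, and be $0$ otherwise. The function $g$ will say whether a terminal is a source, a sink, or switched off. We first show that the resulting supply is almost linear.

\begin{lemma}
\label{lem:linear}
We have $\rho^2\le 3.5\,\lambda^2/\ell$ and $\norm{T_\rho g/p-\lambda u}_2\le28\lambda^2$, where $u$ denotes the identity function on $\R$.
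\end{lemma}

\begin{proof}
Since $\mu=\E[Z\mid Z>r]\ge\max\{r,\sqrt{2/\pi}\}$, we have $r+1\le3\mu$. Since $p\ge\varphi(r+1)$, we have
\[
\ell\le\tfrac12(r+1)^2+\ln\sqrt{2\pi}\le\tfrac32(r+1)^2\le14\mu^2.
\]
This gives the first claim.

The function $g$ has mean zero, and $\E[g(Z)Z]=2\varphi(r)=2p\mu$. So the part of $T_\rho g/p$ of Hermite degree at most one is $2\rho\mu u=\lambda u$. Let $\nu=(2\ell)^{-1/2}<1$, and note that $(\rho/\nu)^2\le7\lambda^2\le1$. The part of degree at least two has norm at most $(\rho/\nu)^2\norm{T_\nu g}_2/p$. By hypercontractivity,
\[
\norm{T_\nu g}_2\le(2p)^{1/(1+\nu^2)}\le(2p)^{1-\nu^2}=2p\,\beta^{\nu^2}\le2\sqrt e\,p\le4p.
\]
This gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Let $m=\lfloor k/2\rfloor$ and
\[
d=\left\lfloor\frac{\ln(\eps^2k/\beta^2)}{2\rho^2}\right\rfloor.
\]
By Lemma~\ref{lem:linear} and the assumptions on $\eps$ and $k$, we have $\rho\le10^{-3}$, $d\ge10^5$, and $d=\Omega(\ell\ln(\eps^2k/\beta^2)/\eps^2)$. Apply Lemma~\ref{lem:encoding} with $\delta=1/4$ to obtain $\theta_1,\dots,\theta_N$, where $N=\lfloor e^{d/64}\rfloor$.

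\medskip
{\noindent\bf Choice of the terminals.}
Draw $t_1,\dots,t_m$ independently from $\gamma$. Write $g_{ij}=g(\inner{t_i,\theta_j})$, and define
\[
F_j(a)=\frac1{pm}\sum_{i}g_{ij}K(a,t_i),
\qquad
B_j=\frac{(1+1/\beta)\,|\{i:g_{ij}=1\}|+(1/\beta)\,|\{i:g_{ij}=0\}|}{pm}.
\]
We have $\E B_j\le4$. By Lemma~\ref{lem:sampling}, the expected $L_1$ distance between $F_j$ and $(T_\rho g)(\inner{\cdot,\theta_j})/p$ is at most $2\beta e^{\rho^2d}/\sqrt m\le2\eps\sqrt{k/m}\le3\eps$.

Call $j$ \emph{good} if $B_j\le16$ and this distance is at most $12\eps$. By Markov's inequality, each $j$ is good with probability at least $1/2$. Fix $t_1,\dots,t_m$ so that at least $N/2$ indices are good. For a good $j$, Lemma~\ref{lem:linear} gives
\begin{equation}
\label{eq:force}
\norm{F_j-\lambda\inner{\cdot,\theta_j}}_1\le12\eps+28\lambda^2\le0.042\,\lambda\le\frac{\lambda}{8\sqrt{2\pi}}.
\end{equation}
We encode bits only at good indices, and set $\sigma_j=1$ at the others.

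\medskip
{\noindent\bf Construction of $G_\sigma$.}
Let $\xi=(1+1/\beta)\lambda/\sqrt{2\pi}$. Start from the undirected cell graph of Lemma~\ref{lem:encoding}, with all weights multiplied by $\xi$. Add two terminals $i^+$ and $i^-$ for each $i\in[m]$. For every cell $C$, let
\[
c_{i,C}=\frac1{pm}\int_CK(a,t_i)\,d\gamma(a)>0.
\]
Add the edges $i^+\to C$ and $C\to i^-$ with weight $c_{i,C}$, and their reverses with weight $c_{i,C}/\beta$. The graph is strongly connected, and the weights of opposite edges differ by a factor of at most $\beta$. So it is $\beta$-balanced, and it is undirected when $\beta=1$.

\medskip
{\noindent\bf Recovering a bit from a terminal cut.}
For a good $j$, the query is
\[
S_j=\{i^+:g_{ij}=1\}\cup\{i^-:g_{ij}\ne-1\}.
\]
A cut $U$ with $U\cap T=S_j$ is specified by a labeling $y$ of the cells. The four edges between a cell $C$ and $\{i^+,i^-\}$ contribute the following to its weight:
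\begin{itemize}
\item $(1+1/\beta)\,c_{i,C}\,(1-y(C))$ if $g_{ij}=1$;
\item $(1+1/\beta)\,c_{i,C}\,y(C)$ if $g_{ij}=-1$;
\item $c_{i,C}/\beta$ if $g_{ij}=0$, since exactly one of $C\to i^+$ and $i^-\to C$ is cut.
\end{itemize}
Since $\sum_Cc_{i,C}=1/(pm)$, the weight of the cut is $B_j-(1+1/\beta)\int F_j\,y\,d\gamma+\xi P_\sigma(y)$. By~\eqref{eq:force}, this is within $\xi/8$ of
\[
B_j+\xi\Bigl(P_\sigma(y)-\int L_j\,y\,d\gamma\Bigr).
\]
Let $\tau_j=B_j-\xi/8$, which does not depend on $\sigma$. Lemma~\ref{lem:encoding} now gives
\[
\cut_{G_\sigma}(S_j)\ge\tau_j\ \text{ if }\sigma_j=1,
\qquad
\cut_{G_\sigma}(S_j)\le B_j-\tfrac34\xi+\tfrac18\xi=\tau_j-\tfrac12\xi\ \text{ if }\sigma_j=0.
\]
The second inequality shows that $\tau_j\ge\xi/2$. We also have $\tau_j\le16$ and $\xi\ge150\eps$, so
\[
\tau_j-\xi/2\le\tau_j(1-\xi/32)\le\tau_j/(1+4\eps).
\]

We have built a $(1/\eps)$-bounded $(1+4\eps)$-separated family of length at least $N/2=2^{\Omega(d)}$. After rescaling, a $(1\pm\eps)$ sketch has factor $(1+\eps)/(1-\eps)<1+4\eps$. The theorem follows from Lemma~\ref{lem:reduction} with $\eta=\eps$.
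\end{proof}

\section{Terminal Cut Sketch for General Directed Graphs}

In this section, we remove the reverse edges at the terminals. A terminal that is switched off then costs nothing, and we can place almost all of the supply on the correct side of the hyperplane.

\ThmDirected*

Set
\[
\delta=\frac1{12q},\qquad r_0=\sqrt{\frac{\ln k}{8}},\qquad \rho=\frac{4\ln(6/\delta)}{r_0},\qquad r=r_0\sqrt{1-\rho^2},\qquad A=\frac{\delta}{\Phibar(r_0)}.
\]
For large $k$, we have $\rho\le1/2\le r_0$. Let $g=\mathbf 1[u>r]$ and $f=A\cdot T_\rho g$.

\begin{lemma}
\label{lem:steep}
We have $0\le f(u)\le\delta$ for $u\le0$, and $\E\bigl[(\sqrt{2\pi}\,Z_+-f(Z))_+\bigr]\le3/16$.
\end{lemma}

\begin{proof}
Explicitly, $f(u)=\delta\,\Phibar(r_0-\rho u/\sqrt{1-\rho^2})/\Phibar(r_0)$. So $f$ is positive and increasing, and $f(0)=\delta$. Since $-(\ln\Phibar)'(x)\ge x$ for all $x$,
\[
f(1/2)\ge\delta\,\frac{\Phibar(r_0-\rho/2)}{\Phibar(r_0)}\ge\delta\,e^{(\rho/2)(r_0-\rho/2)}\ge\delta\,e^{\rho r_0/4}=6.
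\]
Hence $f(u)\ge\sqrt{2\pi}\,u$ on the interval $[1/2,\,6/\sqrt{2\pi}]$. The integral of $\sqrt{2\pi}\,u\,\varphi(u)$ over the rest of $[0,\infty)$ is $(1-e^{-1/8})+e^{-9/\pi}\le3/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $m=\lfloor k/2\rfloor$ and $d=\lfloor\ln k/(8\rho^2)\rfloor$. Apply Lemma~\ref{lem:encoding} with the above $\delta$ to obtain $\theta_1,\dots,\theta_N$, where
\[
N=\lfloor e^{\delta^2d/4}\rfloor=2^{\Omega(\log^2k/(q^2\log^2(2q)))}.
\]

{\noindent\bf Choice of the terminals.}
Draw $t_1,\dots,t_m$ independently from $\gamma$, and let
\[
F_j^{\pm}(a)=\frac Am\sum_{i}g(\pm\inner{t_i,\theta_j})K(a,t_i).
\]
We have $\Phibar(r_0)\ge\varphi(r_0+1)\ge e^{-r_0^2-2}$, so $A\le e^2\delta k^{1/8}$. Also $e^{\rho^2d}\le k^{1/8}$. By Lemma~\ref{lem:sampling}, for each sign, the expected $L_1$ distance between $F_j^\pm$ and $f(\pm\inner{\cdot,\theta_j})$ is $O(\delta k^{-1/4})\le\delta/4$.

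Call $j$ \emph{good} if the two distances sum to at most $\delta$. By Markov's inequality, we can fix $t_1,\dots,t_m$ so that at least $N/2$ indices are good. As before, we encode bits only at good indices.

\medskip
{\noindent\bf Construction of $G_\sigma$.}
Take the weighted cell graph of Lemma~\ref{lem:encoding}, and add terminals $i^+$ and $i^-$ for each $i\in[m]$. For every cell $C$, add the edges $i^+\to C$ and $C\to i^-$, each with weight $\frac Am\int_CK(a,t_i)\,d\gamma(a)$.

\medskip
{\noindent\bf Recovering a bit from a terminal cut.}
For a good $j$, the query is
\[
S_j=\{i^+:\inner{t_i,\theta_j}>r\}\cup\{i^-:\inner{t_i,\theta_j}\ge-r\}.
\]
No edge is cut at a terminal $i^+\notin S_j$ or at a terminal $i^-\in S_j$. So the cut given by a labeling $y$ has weight $\int\bigl(F_j^+(1-y)+F_j^-y\bigr)\,d\gamma+P_\sigma(y)$. Writing $u=\inner{a,\theta_j}$, this is within $\delta$ of
\begin{equation}
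\label{eq:directed}
\int\bigl(f(u)(1-y)+f(-u)\,y\bigr)\,d\gamma+P_\sigma(y).
\end{equation}

If $\sigma_j=0$, take $y=y_j$. By Lemmas~\ref{lem:steep} and~\ref{lem:encoding}, \eqref{eq:directed} is at most $2\delta$. Hence $\cut_{G_\sigma}(S_j)\le3\delta=1/(4q)$.

If $\sigma_j=1$, the same two lemmas show that for every $y$, \eqref{eq:directed} is at least
\[
\int\bigl((L_j)_+(1-y)+(L_j)_-\,y\bigr)\,d\gamma-\frac38+P_\sigma(y)
=1-\int L_j\,y\,d\gamma-\frac38+P_\sigma(y)\ge\frac58.
\]
Hence $\cut_{G_\sigma}(S_j)\ge5/8-\delta\ge1/2$.

This is a $2$-bounded $2q$-separated family of length at least $N/2$, with all thresholds equal to $1/2$. The theorem follows from Lemma~\ref{lem:reduction} with $\eta=1$.
\end{proof}

\section{Flow Sketch for Undirected Graphs}

In this section, we prove the lower bound for multicommodity flows.

\ThmFlow*

Section~\ref{sec:arrangement} defines the hyperplanes, Section~\ref{sec:flowgraph} builds the graph and the queries, and Section~\ref{sec:flowvalue} bounds the flow values. The construction has two parameters: an integer $R\ge3$, which controls the gap, and a power of two $s\ge2$. Let
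\[
d=Rs,\qquad g=R^3+R,\qquad N=\lfloor e^{s/(6R)}\rfloor.
\]

\subsection{The Arrangement}
\label{sec:arrangement}

\begin{lemma}
\label{lem:sets}
There are sets $I_1,\dots,I_N\subseteq[d]$ of size $s$ with $|I_j\cap I_{j'}|\le2s/R$ for all $j\ne j'$.
\end{lemma}

\begin{proof}
Split $[d]$ into $s$ groups of size $R$, and let each set pick one uniformly random element from every group. By the Chernoff bound, a fixed pair violates the condition with probability at most $e^{-s/(3R)}$. There are fewer than $N^2$ pairs.
\end{proof}

For each $j$, let $\mathcal B_j$ be an orthonormal basis of the coordinate subspace $\R^{I_j}$ in which all entries on $I_j$ are $\pm1/\sqrt s$. The normalized rows of a Hadamard matrix form such a basis. Let $X=\sqrt{20d}$. The hyperplanes of \emph{type $j$} are
\[
\{a:\inner{h,a}=z/\sqrt s\},\qquad h\in\mathcal B_j,\quad z\in\mathbb Z,\quad|z|\le X\sqrt s.
\]
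Normals of different types have different supports, so all these hyperplanes are distinct. We use the cell graph of all of them, and give each facet the type of its hyperplane. For $i\in[d]$, define
\[
\Omega_{i,+}=\{a:\norm a_2\le X,\ a_i\ge1\},\qquad
\Omega_{i,-}=\{a:\norm a_2\le X,\ a_i\le-1\}.
\]
Negating coordinate $i$ exchanges these two sets and preserves $\gamma$. All $2d$ sets have the same Gaussian measure, which we call $p$.

\begin{lemma}
\label{lem:arrangement}
The following statements hold.
\begin{enumerate}
\item $1/10\le p\le1/2$.
\item The facets of type $j$ have total area at most $4s^{3/2}$.
\item Let $i\in I_j$. If a cell $C$ meets $\Omega_{i,+}$ and a cell $C'$ meets $\Omega_{i,-}$, then at least $s$ hyperplanes of type $j$ separate $C$ from $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Markov's inequality, $\gamma(\norm a_2>X)\le1/20$. Since $0.15\le\Phibar(1)\le1/2$, this gives (1). For (2), the total area is at most $s\sum_{z\in\mathbb Z}e^{-z^2/(2s)}\le s(1+\sqrt{2\pi s})\le4s^{3/2}$.

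For (3), pick $a\in C\cap\Omega_{i,+}$ and $a'\in C'\cap\Omega_{i,-}$. Then
\[
2\le a_i-a_i'=\sum_{h\in\mathcal B_j}h_i\inner{h,a-a'}\le\frac1{\sqrt s}\sum_{h\in\mathcal B_j}|\inner{h,a-a'}|.
\]
Both $\inner{h,a}$ and $\inner{h,a'}$ lie in $[-X,X]$. So at least $\sqrt s\,|\inner{h,a-a'}|-1$ hyperplanes with normal $h$ separate the two points. Summing over $h\in\mathcal B_j$ gives at least $2s-s=s$.
\end{proof}

\subsection{Graph Construction}
\label{sec:flowgraph}

Erd\H{o}s and Sachs~\cite{ES63} showed that for all $\Delta,g\ge3$, there is a $\Delta$-regular graph with girth at least $g$ and at most $4\Delta^g$ vertices. Take $\Delta=2d$, and let $H$ be the bipartite double cover of this graph. Then $H$ is $2d$-regular, has girth at least $g$, and has at most $(2d)^{2g}$ vertices. By K\H{o}nig's theorem, its edges split into $2d$ perfect matchings. We color these matchings with the $2d$ colors $(i,+)$ and $(i,-)$ for $i\in[d]$.

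\medskip
{\noindent\bf Construction of $G_\sigma$.}
The terminals are the vertices of $H$. There is a Steiner vertex $(v,C)$ for every $v\in V(H)$ and every cell $C$. There are three kinds of undirected edges.
\begin{itemize}
\item \emph{Terminal edges.} Join $v$ to $(v,C)$ with capacity $2s\cdot\gamma(C)$.
\item \emph{Link edges.} For every edge $\{v,v'\}$ of $H$ with color $\chi$, and every cell $C$ that meets $\Omega_\chi$, join $(v,C)$ to $(v',C)$ with capacity $2R\cdot\gamma(C\cap\Omega_\chi)$.
\item \emph{Facet edges.} For every $v$ and every facet $F$ of type $j$ between cells $C$ and $C'$, join $(v,C)$ to $(v,C')$. The capacity is $R\sqrt s\cdot\area(F)$ if $\sigma_j=1$, and $2\sqrt s\cdot\area(F)$ if $\sigma_j=0$.
\end{itemize}

{\noindent\bf The queries.}
The query $D_j$ has one commodity $(v,i)$ for every $v\in V(H)$ and $i\in I_j$. Its \emph{route} is the walk $v=v_0,v_1,\dots,v_R$ in $H$ whose edges have the alternating colors $(i,+),(i,-),(i,+),\dots$. This walk never backtracks and $R<g$, so it is a path. The commodity has demand $p$ between $v_0$ and $v_R$.

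Every color class is a perfect matching. Hence, for fixed $i$ and a fixed position $l$, the map $v\mapsto v_l$ is a permutation of $V(H)$.

\subsection{Recovering a Bit from a Flow Value}
\label{sec:flowvalue}

\begin{lemma}
\label{lem:heavy}
If $\sigma_j=1$, then $\flow_{G_\sigma}(D_j)\ge1$.
\end{lemma}

\begin{proof}
Consider a commodity $(v,i)$. For $a\in\Omega_{i,+}$, let $a^*\in\Omega_{i,-}$ be obtained by negating coordinate $i$. Send $d\gamma(a)$ units along
\[
v_0\to(v_0,[a])\to(v_1,[a])\rightsquigarrow(v_1,[a^*])\to(v_2,[a^*])\rightsquigarrow(v_2,[a])\to(v_3,[a])\rightsquigarrow\cdots,
\]
where $\rightsquigarrow$ follows the facet edges along the segment between $a$ and $a^*$. After its $R$-th link edge, the path takes the terminal edge to $v_R$. This routes $p$ units. We check the three kinds of capacities.

\emph{Terminal edges.} For each $i\in I_j$, one commodity starts at a given terminal and one ends there. Each puts at most $\gamma(C)$ units on the edge from that terminal to the cell $C$. The total is at most $2s\cdot\gamma(C)$.

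\emph{Link edges.} An edge of $H$ with color $\chi=(i,\pm)$ is used only by commodities with coordinate $i$. For each of the $R$ positions on a route, at most two of them use it, one in each direction. Each use puts $\gamma(C\cap\Omega_\chi)$ units on the link edge for the cell $C$. The total is at most $2R\cdot\gamma(C\cap\Omega_\chi)$.

\emph{Facet edges.} For each $i\in I_j$, exactly $R-1$ commodities have a given vertex of $H$ as an internal vertex of their route. In the cell graph at that vertex, each of them sends, up to direction, a part of the flow of Lemma~\ref{lem:reflection} for the $i$-th coordinate vector and $\omega=1$. So the load on a facet $F$ of type $j'$ is at most
\[
R\sum_{i\in I_j}|(h_F)_i|\cdot\area(F)=\frac{R\,|I_j\cap I_{j'}|}{\sqrt s}\cdot\area(F).
\]
For $j'=j$, this is $R\sqrt s\cdot\area(F)$, which is the capacity because $\sigma_j=1$. For $j'\ne j$, it is at most $2\sqrt s\cdot\area(F)$ by Lemma~\ref{lem:sets}, which is within the capacity for either value of $\sigma_{j'}$.
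\end{proof}

\begin{lemma}
\label{lem:light}
If $\sigma_j=0$, then $\flow_{G_\sigma}(D_j)\le110/(R-1)$.
\end{lemma}

\begin{proof}
Give length $1$ to terminal edges, length $1/R^2$ to link edges, length $1/s$ to facet edges of type $j$, and length $0$ to all other facet edges. The graph $H$ has $d\,|V(H)|$ edges. By Lemma~\ref{lem:arrangement}(1) and (2), the sum of capacity times length over all edges of $G_\sigma$ is at most
\begin{equation}
\label{eq:volume}
|V(H)|\left(2s+\frac{d\cdot2Rp}{R^2}+\frac{2\sqrt s\cdot4s^{3/2}}{s}\right)\le11s\,|V(H)|.
\end{equation}

We claim that every path $P$ in $G_\sigma$ between the two terminals of a commodity $(v,i)$ has length at least $R-1$. This is immediate if $P$ has at least $R^3$ link edges, so suppose it has fewer.

The link edges of $P$ project to a walk from $v_0$ to $v_R$ in $H$. This walk and the route $e_1,\dots,e_R$ of the commodity together have fewer than $g$ edges, so their union is a tree. The walk therefore traverses every $e_l$, and the first traversals occur in the order $e_1,\dots,e_R$.

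For $1\le l\le R-1$, consider the part of $P$ between the first traversal of $e_l$ and the first traversal of $e_{l+1}$. One of its ends is in a cell that meets $\Omega_{i,+}$, and the other is in a cell that meets $\Omega_{i,-}$. If this part contains a terminal edge, its length is at least $1$. If it does not, then the cell changes only along facet edges, and each of these crosses a single hyperplane. By Lemma~\ref{lem:arrangement}(3), the part then contains at least $s$ facet edges of type $j$, so its length is again at least $1$. The $R-1$ parts are disjoint, which proves the claim.

The total demand of $D_j$ is $ps\,|V(H)|$. If $\lambda$ times every demand can be routed, then the claim and~\eqref{eq:volume} give $\lambda\,ps\,(R-1)\le11s$. The lemma follows from $p\ge1/10$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $R=\lceil220q\rceil+1$, so that $g=O(q^3)$. If the constant $c$ is small enough, then $g\le\log k/(20\log\log k)$. This implies $k^{1/(4g)}\ge(\log k)^5\ge24R^2$.

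Let $s$ be the largest power of two with $(2Rs)^{2g}\le k$. Then $H$ has at most $k$ vertices, and
\[
\frac{s}{6R}\ge\frac{k^{1/(2g)}}{24R^2}\ge k^{1/(4g)}.
\]
Hence $N\ge2^{k^{1/(4g)}}=2^{k^{\Omega(1/q^3)}}$.

By Lemmas~\ref{lem:heavy} and~\ref{lem:light}, the graphs $G_\sigma$ and the queries $D_j$ form a $2q$-separated family of length $N$, with all thresholds equal to $1$. It is $k^2$-bounded, because each demand is $p\ge1/10$ and each query has at most $ks\le k^2$ commodities. The theorem follows from Lemma~\ref{lem:reduction} with $\eta=1$.
\end{proof}

\end{document}
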